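\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jy}{\langle y\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
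\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{Self-similar blowup and non-uniqueness for the supercritical biharmonic map heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the extrinsic biharmonic map heat flow into round spheres when the dimension $d$ of the domain is at least five.
We construct infinitely many self-similar shrinkers, together with unstable expanders which issue from the same cones, and we transplant them to an arbitrary closed manifold.
As a result, each map in an $H^2$-dense set of smooth initial data has uncountably many evolutions.
All of them satisfy the energy identity and are smooth except at one point of space-time.
The target may be taken to be $S^d$ if $5\le d\le 9$, and a sphere of larger dimension if $d\ge 10$.
Such non-uniqueness is known to be impossible for $d\le 4$.
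\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to show that, in every supercritical dimension, the (extrinsic) biharmonic map heat flow fails to determine the future of smooth initial data.
We start from the work of Cooper~\cite{C20}, who found an equivariant biharmonic map from $\R^5$ into $S^5$ as a heteroclinic orbit of a fourth-order ODE.
In the critical dimension the study of this ODE was aimed at singularities of the flow~\cite{C15}.
We take up that question above the critical dimension.

Let $M$ be a closed Riemannian manifold of dimension $d$, and let $S^n\subset\R^{n+1}$ be the unit sphere.
The heat flow of the bi-energy $E_2[u]:=\int_M|\Delta u|^2$ is
\begin{equation}\label{eq:flow}
\p_t u+(\Delta^2u)^\top=0,
\end{equation}
where $\top$ is the projection onto $T_uS^n$.
Smooth solutions satisfy
\begin{equation}\label{eq:energy}
E_2[u(t_2)]+2\int_{t_1}^{t_2}\!\!\int_M|\p_tu|^2=E_2[u(t_1)].
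\end{equation}
For $d\le3$ smooth solutions exist for all time~\cite{Lamm}.
For $d=4$ there are global weak solutions~\cite{G06,Wang}, and singularities do occur~\cite{C15,LY}.
Nevertheless, weak solutions with non-increasing energy are unique~\cite{Rupflin,HHW}.
Much less is known for $d\ge5$.
Moser~\cite{Moser} constructed global weak solutions for $d\le 8$.
Hineman, Huang and Wang~\cite{HHW} proved uniqueness under a Serrin condition, or when certain scale-invariant Morrey norms are small.
We know of no earlier example of non-uniqueness, nor of a self-similar singularity; the absence of results on expanders is pointed out in~\cite{MBN}.

We now describe the self-similar solutions.
The map $U(x/|t|^{1/4})$ solves~\eqref{eq:flow} on $\R^d$ if
\begin{equation}\label{eq:profile}
(\Delta^2U)^\top=\eps\,y\cdot\nabla U,
\end{equation}
with $\eps=-1/4$ for $t<0$ and $\eps=1/4$ for $t>0$.
A \emph{shrinker} (resp., \emph{expander}) is a smooth non-constant solution $U:\R^d\to S^n$ with $\eps=-1/4$ (resp., $\eps=1/4$) such that $|\nabla^iU|\le C\jy^{-i}$ for $i\le4$.
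The equation then gives $y\cdot\nabla U=O(\jy^{-4})$.
Hence $U(ry)$ converges, as $r\to\infty$, to a $0$-homogeneous map, which we call the \emph{cone} of $U$.

Let $\Omega:S^{d-1}\to S^{n-1}$ be a map whose components are spherical harmonics of degree $k\ge1$.
We look for profiles of the form
\begin{equation*}
\Upsilon(\phi)(y):=\big(\Omega(y/|y|)\sin\phi(s),\ \cos\phi(s)\big),\qquad s=\log|y|.
\end{equation*}
We set
\begin{equation*}
a:=d-4,\quad \lambda:=k(k+d-2),\quad \Lambda:=\lambda(\lambda+2a),\quad b(\phi):=a+2+\lambda\cos^2\phi,
\end{equation*}
and $\cD:=\p_s^2+a\p_s$.
Then~\eqref{eq:profile} becomes
\begin{equation}\label{eq:ODE}
\cB[\phi]:=\cD^2\phi-\big(2b+6(\phi')^2\big)\cD\phi+4a(\phi')^3+\Big(\lambda(\phi')^2+\frac\Lambda2\Big)\sin2\phi=\eps e^{4s}\phi'.
\end{equation}
For $\Omega=\mathrm{id}$ and $\eps=0$ this is the equation of~\cite{C20}.
We assume throughout that $d\ge5$ and that $\Lambda$ exceeds the sharp constant in Rellich's inequality:
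\begin{equation}\label{eq:Rellich}
\Lambda>\frac{d^2(d-4)^2}{16}.
\end{equation}
For $\Omega=\mathrm{id}$ this holds exactly when $d\le9$, the range in which the equator map is unstable~\cite{HT}.
In any dimension it holds once $k\ge d/4$, and a normalised orthonormal basis of the harmonics of degree $k$ provides a map $\Omega$.
We let $n_d:=d$ for $d\le9$.
For $d\ge10$ we let $n_d$ be the dimension of the space of spherical harmonics of degree $\lceil d/4\rceil$.
Thus a suitable $\Omega$ exists whenever $n\ge n_d$.

Before stating our results we recall the harmonic map analogue.
There, equivariant shrinkers into $S^d$ exist for $3\le d\le6$~\cite{Fan} and not for $d\ge7$~\cite{BW}, while harmonics of higher degree give shrinkers in all dimensions $d\ge3$~\cite{G02}.
Expanders, and non-uniqueness from singular initial data, are studied in~\cite{GR,GGM,Li}.
The passage from a shrinker to an expander is explored in~\cite{BB}.
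These works use second-order shooting, the maximum principle, or a Gaussian-weighted energy, none of which is at our disposal for~\eqref{eq:profile}.

Our first theorem supplies the profiles.
Roughly, an expander is \emph{unstable} if the linearised flow has a non-trivial solution which vanishes at $t=0$.
The precise definition is in Section~\ref{sect:unstable}.

\begin{theorem}\label{thm:profiles}
Suppose that $d\ge5$ and that~\eqref{eq:Rellich} holds.
There are $c>0$ and an odd multiple $\phi_\infty$ of $\pi/2$ such that the cones $\cC_\ell:=\Upsilon(\phi_\infty+\ell)$ have the following properties.
\begin{enumerate}[(i)]
\item There are infinitely many shrinkers $\Upsilon(\phi_j)$, with cones $\cC_{\ell_j}$, where $\ell_j\to0$.
\item If $|\ell|\le c$, then $\cC_\ell$ is the cone of at least $c\,\big|\log|\ell|\big|$ unstable expanders $\Upsilon(\phi)$, and of infinitely many if $\ell=0$.
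\end{enumerate}
\end{theorem}

These solutions have infinite energy.
Our main theorem shows that the behaviour they describe occurs on every closed manifold, arbitrarily close to every map, and arbitrarily soon.

\begin{theorem}\label{thm:main}
Let $M$ be a closed Riemannian manifold of dimension $d\ge5$, and let $n\ge n_d$, $f\in C^\infty(M;S^n)$, $x_0\in M$ and $\eta>0$.
Then there exist $u_0\in C^\infty(M;S^n)$, homotopic to $f$ and with $\|u_0-f\|_{H^2}<\eta$, times $0<T<T'<\eta$, and uncountably many distinct maps $u:M\times[0,T']\to S^n$ with $u(\cdot,0)=u_0$, each of which has the following properties.
\begin{enumerate}[(i)]
\item Away from the single point $(x_0,T)$, $u$ is a smooth solution of~\eqref{eq:flow}, and
\begin{equation*}
|\nabla^iu(x,t)|\le C_i\big(\dist(x,x_0)+|t-T|^{1/4}\big)^{-i}\quad\text{for all }i\ge 0.
\end{equation*}
\item $u$ is a weak solution, $u\in C([0,T'];H^2)$, and~\eqref{eq:energy} holds for all $0\le t_1\le t_2\le T'$.
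\item In normal coordinates at $x_0$, the maps $u(rx,T+r^4t)$ converge as $r\searrow0$ to $U^-(x/|t|^{1/4})$ for $t<0$ and to $U^+(x/t^{1/4})$ for $t>0$. Here $U^-$ is a shrinker and $U^+$ is an expander with the same cone.
\end{enumerate}
We can choose $u_0$ so that the number of different expanders occurring in (iii) exceeds any given integer.
If $n=d\le9$ and $M$ is connected and oriented, then we can also arrange that the degree of $u(\cdot,t)$ changes at $t=T$ for some of these solutions and not for others.
\end{theorem}

Thus the four-dimensional uniqueness theorem has no counterpart in any higher dimension.
The solutions above also have finite Morrey norms of the kind used in~\cite{HHW}, so the smallness assumption there cannot be weakened to finiteness.
We make no claim about the stability of these singularities, or about isolated singularities with target $S^d$ when $d\ge10$.

Next, we explain the sources of our methods.
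Each profile is a small copy of an entire biharmonic map, joined to a solution which is close to the equator.
Constructions of this type are known for second-order equations~\cite{Bizon,BB,CRS}.
At fourth order they require non-degeneracy at both ends.
At the inner end we obtain it by combining Cooper's monotone energy and shooting scheme with a new barrier and a Pohozaev identity; no computer assistance is needed.
At the outer end we use explicit solutions of the linearised equation.
That an unstable self-similar solution leads to non-uniqueness is an idea of Jia and \v{S}ver\'ak~\cite{JS}.
That it can inherit its instability from a steady state is due to Vishik, see~\cite{ABC}.
For Ricci flow, related results on non-uniqueness and on closed realisations of shrinkers are in~\cite{AK,Stolarski}.
Our gluing argument is a parabolic version of the theory of conical operators in~\cite{LM}.

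The paper is organised as follows.
Section~\ref{sect:prelim} collects the basic properties of~\eqref{eq:ODE}.
In Section~\ref{sect:hetero} we find the heteroclinic orbit, and in Section~\ref{sect:infinity} we study solutions near $s=\infty$.
We match the two in Section~\ref{sect:match}.
In Section~\ref{sect:unstable} we prove instability and complete the proof of Theorem~\ref{thm:profiles}.
Section~\ref{sect:glue} contains the gluing theorem, and Section~\ref{sect:final} the proof of Theorem~\ref{thm:main}.

{\bf Notation.}
The letters $c$ and $C$ stand for positive constants which may change from line to line, and $\jy:=(1+|y|^2)^{1/2}$.
The \emph{state} of a function $\phi$ at $s$ is $(\phi,\phi',\phi'',\phi''')(s)$.
We write $K(x,t)$ for the kernel of $e^{-t\Delta^2}$ on $\R^d$, extended by zero to $t\le0$.
The function $K(\cdot,1)$ is a Schwartz function, so $K$ is smooth away from the origin of $\R^{d+1}$.

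\section{Preliminaries}\label{sect:prelim}
We first derive~\eqref{eq:ODE}.
The map $r^\mu\Omega$ is biharmonic for $\mu\in\{k,\,k+2,\,-k-a,\,-k-2-a\}$.
Therefore
\begin{equation*}
r^4\Delta^2\big(f(s)\Omega\big)=\big(\cD^2f-2(\lambda+a+2)\cD f+\Lambda f\big)\Omega,
\end{equation*}
and the same formula with $\lambda=\Lambda=0$ holds for radial functions.
We apply this to the components of $U=\Upsilon(\phi)$, and use
\begin{equation*}
\Im\big(e^{-i\phi}\cD^2e^{i\phi}\big)=\cD^2\phi-6(\phi')^2\cD\phi+4a(\phi')^3.
\end{equation*}
With $\mathbf e:=(\Omega\cos\phi,-\sin\phi)$ we find $(\Delta^2U)^\top=r^{-4}\cB[\phi]\,\mathbf e$ and $y\cdot\nabla U=\phi'\mathbf e$, which gives~\eqref{eq:ODE}.
This equation is invariant under $\phi\mapsto-\phi$ and $\phi\mapsto\phi+\pi$.

Next, let $\eps=0$, and set $v:=\phi'$, $z:=\cD\phi=v'+av$ and $\Pi:=z'-2bv-2v^3$.
The equation $\cB[\phi]=0$ is equivalent to
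\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
v''+av'&=2bv+2v^3+\Pi,\\
\Pi'+a\Pi&=(\lambda v^2-\Lambda/2)\sin2\phi.
\end{aligned}
\right.
\end{equation}
We define
\begin{equation*}
G:=vz'-bv^2-\frac32v^4-\frac12z^2-\frac\Lambda2\cos^2\phi
\quad\text{and}\quad
\cE:=G+2avz-a^2v^2+\frac\Lambda2.
\end{equation*}
Differentiating and using the equation, we get $G'=2a(bv^2+v^4-vz')$.
Hence
\begin{align}
\cE'&=2a\big((v')^2+bv^2+v^4\big),\label{eq:mono}\\
(e^{2as}G)'&=-ae^{2as}\big(z^2+v^4+\Lambda\cos^2\phi\big).\label{eq:poho}
\end{align}
For $k=1$, $\cE$ is the energy of~\cite{C20}.

The equilibria are the multiples of $\pi/2$, and there $\cE=\frac\Lambda2\sin^2\phi$.
At $\phi=0$ the eigenvalues are $k$, $k+2$, $-k-a$ and $-k-2-a$.
At an odd multiple of $\pi/2$ they are the roots of
\begin{equation*}
p(\mu):=(\mu^2+a\mu)^2-2(a+2)(\mu^2+a\mu)-\Lambda.
\end{equation*}
Condition~\eqref{eq:Rellich} says that $p(-a/2)<0$.
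The roots are therefore
\begin{equation*}
\mu_+>0,\qquad \mu_-=-a-\mu_+,\qquad \mu_c=-\frac a2+i\omega,\qquad \bar\mu_c,\qquad\text{with }\omega>0.
\end{equation*}

Finally, we describe the solutions which are regular at the origin.
Adding $\eps e^{4s}$ to the state as a fifth variable makes~\eqref{eq:ODE} an analytic autonomous system.
The origin is a hyperbolic equilibrium with unstable eigenvalues $k$, $k+2$ and $4$.
Its local unstable manifold is an analytic graph over the corresponding three coordinates.
Fix a small $r_*>0$.
For $|\eps|\le r_*$ and $\theta\in\R/2\pi\Z$, let $\Phi(\cdot\,;\theta,\eps)$ be the solution which at $s=0$ lies on this graph over the point $(r_*\cos\theta,r_*\sin\theta,\eps)$.
It depends analytically on $(\theta,\eps)$, and it changes sign when $\theta$ is replaced by $\theta+\pi$.
For $s\le0$ its state is $O(e^{9s/10})$, uniformly in $(\theta,\eps)$.

\begin{lemma}\label{lem:smooth}
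The map $U=\Upsilon(\Phi(\cdot\,;\theta,\eps))$ is smooth in $B_1$.
Each of its derivatives is bounded on $B_{1/2}$, uniformly in $(\theta,\eps)$.
\end{lemma}

\begin{proof}
We have $|\nabla^iU|\le C|y|^{9/10-i}$ for $1\le i\le4$.
Since $d\ge5$, $U\in W^{4,1}(B_1)$ and
\begin{equation*}
\Delta^2U=-\big(|\Delta U|^2+\Delta|\nabla U|^2+2\nabla U\cdot\nabla\Delta U\big)U+\eps\,y\cdot\nabla U.
\end{equation*}
The right-hand side is in $L^q$ for $q<5d/11$.
By the interior $L^q$ estimate and Sobolev's inequality, $\nabla U$ is then locally bounded, and the right-hand side is in $L^q_{\mathrm{loc}}$ for $q<5d/6$.
Repeating this step, it is in $L^q_{\mathrm{loc}}$ for $q<5d$.
Hence $\nabla^3U$ is H\"older continuous, and Schauder estimates finish the proof.
\end{proof}

\section{A heteroclinic orbit which spirals}\label{sect:hetero}
In this section $\eps=0$ and $\Phi_\theta:=\Phi(\cdot\,;\theta,0)$.
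Our goal is the following theorem.
For $d=5$ and $k=1$ its first part is due to Cooper~\cite{C20}.

\begin{theorem}\label{thm:hetero}
There are $\theta_0$ and an odd multiple $\phi_\infty$ of $\pi/2$ such that:
\begin{enumerate}[(i)]
\item the state of $\Phi_{\theta_0}$ converges to $(\phi_\infty,0,0,0)$ as $s\to\infty$;
\item for every large $S$ and for $\theta$ near $\theta_0$, the state of $\Phi_\theta$ at $S$ lies on the local stable manifold of this equilibrium only if $\theta=\theta_0$, and it changes sides there; and
\item the distance from the state of $\Phi_{\theta_0}$ to this equilibrium is not $o(e^{-as})$.
\end{enumerate}
\end{theorem}

We begin with a barrier.
Fix $R$ so large that $2aR^3>\lambda R^2+\Lambda/2$, and that $|\Phi_\theta'(s)|\le R/2$ for all $\theta$ and all $s\le0$.

\begin{lemma}\label{lem:exit}
Let $\phi$ be a non-constant maximal solution of $\cB[\phi]=0$ whose state tends to an equilibrium as $s\to-\infty$.
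Then one of the following holds:
\begin{enumerate}[(i)]
\item there is a first $s_1$ with $|v(s_1)|=R$, and $v'(s_1)\ne0$; or
\item $|v|<R$ on $\R$, and as $s\to\infty$ the state tends to an equilibrium with a larger value of $\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as $|v|\le R$, the second equation of~\eqref{eq:system} gives $|\Pi|\le(\lambda R^2+\Lambda/2)/a<2R^3$.
Suppose that $s_1$ exists and, say, $v(s_1)=R$.
If $v'(s_1)=0$, then the first equation gives $v''(s_1)>0$.
This is impossible, since $v<R$ before $s_1$.

If there is no such $s_1$, then $v''+av'$ is bounded, and hence so are $v'$ and $v''$.
Thus $\phi$ is global, $\cE$ is bounded, and by the equation every derivative of $v$ is bounded.
By~\eqref{eq:mono} we have $v\in L^2(\R)$, so $v$ and its derivatives tend to zero.
The equation now gives $\sin2\phi\to0$, and so $\phi$ converges to a multiple of $\pi/2$.
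The claim about $\cE$ follows from~\eqref{eq:mono}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hetero}]
Let $\Sigma(\theta):=\sgn v(s_1)$ if $\Phi_\theta$ is in case (i) of Lemma~\ref{lem:exit}, and $\Sigma(\theta):=0$ otherwise.
The sets $\{\Sigma=1\}$ and $\{\Sigma=-1\}$ are open, and $\Sigma(\theta+\pi)=-\Sigma(\theta)$.

{\bf Step 1.}
Suppose that $\Sigma(\theta_0)=0$.
The limit $\phi_\infty$ of $\Phi_{\theta_0}$ has $\cE>0$, so it is an odd multiple of $\pi/2$.
Its local stable manifold is an analytic hypersurface.
For large $S$, let $\gamma(\theta)$ be an analytic defining function of this hypersurface, evaluated at the state of $\Phi_\theta$ at $S$.

The two branches of the unstable manifold of $\phi_\infty$ start with $\cE=\Lambda/2$, which is the largest value of $\cE$ at any equilibrium.
Both are therefore in case (i) of Lemma~\ref{lem:exit}.
They are exchanged by $\phi\mapsto2\phi_\infty-\phi$, so they reach $|v|=R$ with opposite signs.
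Now let $\theta\to\theta_0$ with $\gamma(\theta)\ne0$.
By the Hartman--Grobman theorem, $\Phi_\theta$ leaves a small neighbourhood of the equilibrium arbitrarily close to the branch selected by the sign of $\gamma(\theta)$.
After replacing $\gamma$ by $-\gamma$ if necessary, we conclude that
\begin{equation}\label{eq:sign}
\Sigma=\sgn\gamma\quad\text{near }\theta_0.
\end{equation}

{\bf Step 2.}
Suppose that $\gamma$ vanishes identically near $\theta_0$.
Consider the set of parameters near which $\Sigma=0$ and all the orbits converge to $\phi_\infty$.
It is open and non-empty.
It is also closed, by Step~1 and analyticity applied at a limit point.
Hence it is the whole circle, which contradicts $\Phi_{\theta+\pi}=-\Phi_\theta$.

The zeros of $\Sigma$ are therefore isolated.
Since $\Sigma$ is locally constant elsewhere and takes both signs, it changes sign at some zero $\theta_0$.
By~\eqref{eq:sign}, this $\theta_0$ satisfies (i) and (ii).

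{\bf Step 3.}
The function $G$ vanishes to second order at $(\phi_\infty,0,0,0)$.
If (iii) were false, then $e^{2as}G$ would tend to zero as $s\to\infty$.
It also tends to zero as $s\to-\infty$.
This contradicts~\eqref{eq:poho}.
\end{proof}

From now on $\theta_0$ and $\phi_\infty$ are fixed, and $Q:=\Upsilon(\Phi_{\theta_0})$.
By Lemma~\ref{lem:smooth}, $Q$ is a smooth biharmonic map on $\R^d$, and $|\nabla^iQ|\le C_i\jy^{-i}$ for all $i$.

\section{Solutions which are conical at infinity}\label{sect:infinity}
In this section $\eps=\kappa/4$, where $\kappa=\pm1$.
In terms of $\psi:=\phi-\phi_\infty$, equation~\eqref{eq:ODE} reads
\begin{equation}\label{eq:psi}
p(\p_s)\psi+\cR(\psi,\psi',\psi'')=\frac\kappa4e^{4s}\psi',
\end{equation}
where $\cR$ is analytic and vanishes to third order at the origin.
Its linearisation is
\begin{equation}\label{eq:linear}
p(\p_s)\psi=\frac\kappa4e^{4s}\psi'.
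\end{equation}

\begin{lemma}\label{lem:outer}
There are $s_0\in\R$ and a smooth submanifold $\cM^\circ\ni0$ of $\R^4$, of dimension two if $\kappa=-1$ and three if $\kappa=1$, with the following properties.
\begin{enumerate}[(i)]
\item A solution of~\eqref{eq:psi} whose state at $s_0$ is in $\cM^\circ$ exists on $[s_0,\infty)$. Its derivatives up to order four are uniformly bounded, and it converges to a limit $\ell$.
\item The limit $\ell$ is a smooth function on $\cM^\circ$, with $\ell(0)=0$ and $d\ell(0)\ne0$.
\item A solution of~\eqref{eq:linear} whose state at $s_0$ is in $T_0\cM^\circ$ is bounded on $[s_0,\infty)$.
\item If a solution of~\eqref{eq:linear} and its derivatives decay faster than every exponential as $s\to\infty$, then its state at $s_0$ is in the kernel of $d\ell(0)$ in $T_0\cM^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h:=(e^{4s}/4)^{1/3}$ and $\tau:=3h/4$, so that $\p_s=h\p_\tau$.
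Set $Z:=h^3\psi'$ and $\mathbf Z:=(Z,Z_\tau,Z_{\tau\tau})$.
For $1\le i\le4$ we have
\begin{equation}\label{eq:derivs}
\psi^{(i)}=h^{i-4}\big(\p_\tau^{i-1}Z+O(h^{-1}|\mathbf Z|)\big).
\end{equation}
Hence~\eqref{eq:psi} becomes
\begin{equation*}
\psi_\tau=h^{-4}Z,\qquad
Z_{\tau\tau\tau}-\kappa Z=J:=\frac\Lambda2\sin2\psi+\tau^{-1}\cR_1(\tau^{-1},\psi,\mathbf Z),
\end{equation*}
where $\cR_1$ is smooth and vanishes when $\mathbf Z=0$.
The companion matrix $A_\kappa$ of $\p_\tau^3-\kappa$ is hyperbolic.
Its stable subspace $E^s$ has dimension one if $\kappa=-1$ and two if $\kappa=1$.
The solutions on $[\tau_0,\infty)$ with bounded $\mathbf Z$ are precisely the solutions of
\begin{equation*}
\psi=\ell-\int_\tau^\infty h^{-4}Z\,d\tau',\qquad
\mathbf Z=e^{A_\kappa(\tau-\tau_0)}\beta+\mathcal H\,J,\qquad(\ell,\beta)\in\R\times E^s.
\end{equation*}
Here $\mathcal H$ is the usual Green operator, whose stable component vanishes at $\tau_0$.
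It is bounded on $C_b([\tau_0,\infty))$, uniformly in $\tau_0$.

Substitute the first equation into the second.
At the trivial solution, the derivative of the right-hand side with respect to $\mathbf Z\in C_b$ has norm $O(1/\tau_0)$.
We fix $\tau_0$ large, and let $s_0$ be the corresponding value of $s$.
The implicit function theorem gives a smooth family of solutions, parametrised by small $(\ell,\beta)$.
Its derivative at zero is an isomorphism onto the space of solutions of~\eqref{eq:linear} with bounded $\mathbf Z$.
The states at $s_0$ of this family form $\cM^\circ$, and all four claims follow, using~\eqref{eq:derivs}.
\end{proof}

Next, we relate the behaviour of~\eqref{eq:linear} at its two ends.
We write $\mathbf v_\mu:=(1,\mu,\mu^2,\mu^3)$.

\begin{lemma}\label{lem:linear}
For $*\in\{-,c,+\}$, equation~\eqref{eq:linear} has a solution $\psi_*$ whose state is $e^{\mu_*s}(\mathbf v_{\mu_*}+o(1))$ as $s\to-\infty$.
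We can choose $\psi_\pm$ real, in such a way that, as $s\to\infty$, $\psi_+$ is unbounded while $\psi_-$ and its derivatives decay faster than every exponential.
\end{lemma}

\begin{proof}
For $\mu\in\{\mu_c,\mu_+\}$ we take $e^{\mu s}\sum_{j\ge0}c_je^{4js}$, where
\begin{equation*}
c_0=1,\qquad p(\mu+4j)\,c_j=\frac\kappa4(\mu+4j-4)\,c_{j-1}.
\end{equation*}
Then $0<|c_j|\le C^j(j!)^{-3}$.
Thus $\sum c_j\zeta^j$ is a non-constant entire function of order at most $1/3$.
By the Phragm\'en--Lindel\"of principle, such a function is unbounded on every ray.
As $\mu_+>0$, $\psi_+$ is unbounded.

For $\psi_-$ we use a Mellin--Barnes integral.
Let
\begin{equation*}
m(\nu):=\frac1{\Gamma(1+\nu)}\prod_{p(\mu)=0}\Gamma\Big(\nu+\frac\mu4\Big),\qquad
I(s):=\frac1{2\pi i}\int_{\Re\nu=\nu_1}m(\nu)\,e^{-\nu(4s-\log256+i\vartheta)}\,d\nu.
\end{equation*}
Here $\nu_1>-\mu_-/4$, with $\vartheta=0$ if $\kappa=-1$ and $\vartheta=\pi$ if $\kappa=1$.
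By Stirling's formula, $|m(\nu)|\le C|\nu|^Ce^{-3\pi|\Im\nu|/2}$ for large $|\Im \nu|$ in any vertical strip.
We may therefore differentiate under the integral and move the contour.
The identity $p(-4\nu)m(\nu)=256(1+\nu)m(\nu+1)$ gives $p(\p_s)I=-\frac14e^{i\vartheta}e^{4s}I'$, which is~\eqref{eq:linear}.

Since $\nu_1$ may be taken arbitrarily large, $I$ has the stated decay.
The rightmost pole of $m$ is at $\nu=-\mu_-/4$.
It is simple, and its residue is non-zero, because $\Gamma$ is finite and non-zero in the right half-plane.
Moving the contour just past this pole, we see that the state of $I$ is $c_1e^{\mu_-s}(\mathbf v_{\mu_-}+o(1))$ as $s\to-\infty$, with $c_1\in\C\setminus\{0\}$.
We set $\psi_-:=\Re(I/c_1)$.
\end{proof}

We now put the two signs of $\kappa$ into a common form.
By the last two lemmas, the state of $\psi_+$ at $s_0$ is not tangent to $\cM^\circ$.
Hence, near $0$, $\cM^\circ$ lies in a smooth hypersurface $\cM$ which is transverse to this vector.
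We define a smooth function $F$ on $\cM$ as follows:
\begin{itemize}
\item if $\kappa=1$, then $\cM=\cM^\circ$ and $F:=\ell$;
\item if $\kappa=-1$, then $F$ is a defining function of $\cM^\circ$ in $\cM$.
\end{itemize}
In both cases $dF(0)\ne0$, and the state of $\psi_-$ at $s_0$ lies in the kernel of $dF(0)$.
We add a complex multiple of $\psi_+$ to $\psi_c$, so that the real and imaginary parts of its state at $s_0$ are tangent to $\cM$.
This does not affect its asymptotics at $-\infty$.

Write $\Psi_*$ for the state of $\psi_*$.
For $\xi=(\xi_-,\xi_c,\xi_+)\in\R\times\C\times\R$ set
\begin{equation*}
P(s)\xi:=\xi_-e^{-\mu_-s}\Psi_-(s)+\Re\big(\xi_ce^{-\mu_cs}\Psi_c(s)\big)+\xi_+e^{-\mu_+s}\Psi_+(s).
\end{equation*}
Each $P(s)$ is invertible, and $P(s)$ has an invertible limit as $s\to-\infty$.
If the state of $\psi$ is $P(s)\xi(s)$, then~\eqref{eq:psi} becomes
\begin{equation}\label{eq:xi}
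\xi_*'=\mu_*\xi_*+N_*(s,\xi),\qquad *\in\{-,c,+\}.
\end{equation}
Here $N(s,0)=0$ and $|\p_\xi N|\le C|\xi|^2$ for $s\le s_0$ and $|\xi|\le1$.
As $s\to-\infty$, $N(s,\cdot)$ converges locally uniformly to some $N(-\infty,\cdot)$.
The limiting system is $\cB[\phi]=0$, written in the eigencoordinates at $\phi_\infty$.
In these coordinates at $s_0$,
\begin{equation}\label{eq:F}
\cM=\{\xi_+=\Theta(\xi_-,\xi_c)\}\quad\text{and}\quad F(\xi)=\Re(c_F\xi_c)+O(|\xi|^2),
\end{equation}
where $\Theta$ vanishes to second order at $0$ and $c_F\in\C\setminus\{0\}$.

\section{Existence of shrinkers and expanders}\label{sect:match}
We now connect $\Phi(\cdot\,;\theta,\eps)$ to $\cM$.
The first step is a boundary value problem of Shilnikov type on a long interval $[s_0-L,s_0]$.
We use the variable $\sigma:=s-s_0+L\in[0,L]$, and the maximum norm for $\xi$.

\begin{lemma}\label{lem:bvp}
There is a $\delta>0$ with the following property.
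For $L\ge1$ and $\zeta\in\R\times\C$ with $|\zeta|\le\delta$, there is a unique solution $\xi(\sigma;\zeta,L)$ of~\eqref{eq:xi} such that
\begin{equation*}
(\xi_-,\xi_c)(0)=\zeta,\qquad\xi(L)\in\cM,\qquad|\xi(\sigma)|\le2\delta e^{-a\sigma/2}.
\end{equation*}
It depends continuously on $(\zeta,L)$.
As $L\to\infty$ it converges locally uniformly to the orbit $\xi(\cdot\,;\zeta,\infty)$ which starts over $\zeta$ on the local stable manifold of $\phi_\infty$, and
\begin{equation}\label{eq:osc}
e^{aL/2}F\big(\xi(L;\zeta,L)\big)-\Re\big(c_FA(\zeta)e^{i\omega L}\big)\to0.
\end{equation}
Both limits are uniform in $\zeta$.
The function $A$ is continuous, and if $A(\zeta)=0$ then $\xi(\sigma;\zeta,\infty)=o(e^{-a\sigma})$.
\end{lemma}

\begin{proof}
The problem is equivalent to
\begin{align*}
\xi_*(\sigma)&=e^{\mu_*\sigma}\zeta_*+\int_0^\sigma e^{\mu_*(\sigma-\sigma')}N_*\,d\sigma',\qquad *\in\{-,c\},\\
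\xi_+(\sigma)&=e^{\mu_+(\sigma-L)}\Theta\big(\xi_-(L),\xi_c(L)\big)-\int_\sigma^Le^{\mu_+(\sigma-\sigma')}N_+\,d\sigma'.
\end{align*}
On the ball of radius $2\delta$ for the norm $\sup e^{a\sigma/2}|\xi|$ we have $|N|\le C\delta^3e^{-3a\sigma/2}$.
For small $\delta$ the right-hand side is therefore a contraction of this ball, uniformly in $L$.
This remains true for $L=\infty$, where we omit $\Theta$ and use $N(-\infty,\cdot)$; the solutions are then the orbits on the local stable manifold.
By the Arzel\`a--Ascoli theorem, dominated convergence and uniqueness, $\xi$ is continuous in $(\zeta,L)$, including at $L=\infty$.
Dominated convergence also gives
\begin{equation*}
e^{-\mu_cL}\xi_c(L;\zeta,L)\to A(\zeta):=\zeta_c+\int_0^\infty e^{-\mu_c\sigma}N_c\big(-\infty,\xi(\sigma;\zeta,\infty)\big)\,d\sigma,
\end{equation*}
uniformly in $\zeta$.
Together with~\eqref{eq:F} this proves~\eqref{eq:osc}.

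Finally, let $L=\infty$ and $A(\zeta)=0$.
Then $\xi_c(\sigma)=-\int_\sigma^\infty e^{\mu_c(\sigma-\sigma')}N_c\,d\sigma'$, so both $\xi_c$ and $\xi_+$ are $O(e^{-3a\sigma/2})$.
Since $\mu_-<-a$, we also have $\xi_-=o(e^{-a\sigma})$.
\end{proof}

\begin{theorem}\label{thm:match}
There are $c,C>0$ such that, for each large integer $j$, with $\ell^*_j:=e^{-a\pi j/(2\omega)}$:
\begin{enumerate}[(i)]
\item there is a shrinker $\Upsilon(\phi)$ with cone $\cC_\ell$, for some $|\ell|\le C\ell_j^*$; and
\item for every $|\ell|\le c\,\ell_j^*$ there is an expander $\Upsilon(\phi)$ with cone $\cC_\ell$.
\end{enumerate}
Each of these profiles $U$ has $\phi(-\infty)=0$, and has a scale $r_U\in[ce^{-\pi j/\omega},Ce^{-\pi j/\omega}]$ such that $\tilde U:=U(r_U\,\cdot)$ satisfies $|\nabla^i\tilde U|\le C\jy^{-i}$ for $i\le4$.
Moreover, $\tilde U\to Q$ in $C^\infty_{\mathrm{loc}}(\R^d)$ as $j\to\infty$, uniformly in $\ell$.
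\end{theorem}

\begin{proof}
Fix $S$ so large that Theorem~\ref{thm:hetero}(ii) applies, and that the state of $\Phi_{\theta_0}$ at $S$ lies on the local stable manifold over a point $\zeta_0$ with $|\zeta_0|<\delta$.
By Theorem~\ref{thm:hetero}(iii) and Lemma~\ref{lem:bvp}, $A_0:=A(\zeta_0)\ne0$.

For $\theta$ near $\theta_0$ and large $L$, set
\begin{equation*}
r_U:=e^{s_0-L-S}\quad\text{and}\quad\phi(s):=\Phi\big(s-\log r_U;\,\theta,\,\kappa r_U^4/4\big).
\end{equation*}
This solves~\eqref{eq:ODE} with $\eps=\kappa/4$ on $(-\infty,s_0-L]$.
Let $(\zeta,\Xi)(\theta,L)\in(\R\times\C)\times\R$ be the $\xi$-coordinates of the state of $\phi-\phi_\infty$ at $s_0-L$.
They are continuous up to $L=\infty$, where they describe the state of $\Phi_\theta$ at $S$.
Define
\begin{equation*}
F_1(\theta,L):=\Xi-\xi_+(0;\zeta,L)\quad\text{and}\quad F_2(\theta,L):=F\big(\xi(L;\zeta,L)\big).
\end{equation*}
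If $F_1=0$, then $\phi$ continues as the solution from Lemma~\ref{lem:bvp} and arrives on $\cM$.
If $\kappa=-1$ and also $F_2=0$, then it arrives on $\cM^\circ$.
If $\kappa=1$ and $F_2=\ell$, then it arrives on $\cM^\circ$ and converges to $\phi_\infty+\ell$.

Choose a small closed interval $I$ about $\theta_0$ on which $|A(\zeta(\theta,\infty))-A_0|\le|A_0|/4$.
By Theorem~\ref{thm:hetero}(ii) we may assume that $F_1(\cdot,\infty)$ vanishes in $I$ only at $\theta_0$, and has opposite signs at the ends of $I$.
The latter is then true of $F_1(\cdot,L)$ for all large $L$.
Choose $L_0$ with $c_FA_0e^{i\omega L_0}>0$, and set $L_j:=L_0+\pi j/\omega$.
By~\eqref{eq:osc}, for large $j$,
\begin{equation*}
(-1)^jF_2(\theta,L_j)\ge\tfrac12|c_FA_0|\,e^{-aL_j/2}\quad\text{for all }\theta\in I.
\end{equation*}
Hence, if $|\ell|\le c\,\ell_j^*$, then $F_2-\ell$ has opposite signs on $I\times\{L_j\}$ and $I\times\{L_{j+1}\}$.
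By the Poincar\'e--Miranda theorem, $F_1$ and $F_2-\ell$ have a common zero in $I\times[L_j,L_{j+1}]$.
For $\kappa=-1$ we use this with $\ell=0$; the limit of $\phi-\phi_\infty$ is then $O(|\xi(L)|)=O(\ell_j^*)$.

In both cases we obtain a global solution $\phi$.
Its first four derivatives are bounded on $\R$, uniformly in $j$ and $\ell$, by Lemmas~\ref{lem:outer} and~\ref{lem:bvp} and the equation.
Together with Lemma~\ref{lem:smooth}, this gives the bounds on $\tilde U=\Upsilon(\Phi(\cdot\,;\theta,\kappa r_U^4/4))$.
Since $F_1(\cdot,L)\to F_1(\cdot,\infty)$ uniformly, the zeros we have found satisfy $\theta\to\theta_0$ as $j\to\infty$.
Therefore $\tilde U\to Q$.
\end{proof}

\section{The expanders are unstable}\label{sect:unstable}
It is convenient to remove the constraint $|u|=1$.
On any Riemannian manifold, for a map $w$ into $\R^{n+1}\setminus\{0\}$, we set $u:=w/|w|$ and
\begin{equation}\label{eq:ext}
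\cF(w):=u\,(\p_t+\Delta^2)|w|+|w|\big(\p_tu+(\Delta^2u)^\top\big).
\end{equation}
The two terms are orthogonal.
Thus $\cF(w)=0$ if and only if $u$ solves~\eqref{eq:flow} and $(\p_t+\Delta^2)|w|=0$.
The identity $\Delta^2|u|^2=0$ shows that $u\cdot\Delta^2u$ involves only three derivatives of $u$.
By the Leibniz rule,
\begin{equation}\label{eq:structure}
\cF(w)=\p_tw+\Delta^2w-\cN(w),\qquad \cN(w)=\sum c(w)*\nabla^{i_1}w*\dots*\nabla^{i_m}w.
\end{equation}
The sum is finite, the coefficients are smooth on $\R^{n+1}\setminus\{0\}$, and in each term $1\le i_l\le3$ and $i_1+\dots+i_m=4$.

We say that an expander $U$ is \emph{unstable} if there are $\nu\in\C$ with $\Re\nu\ge1$, and a smooth $f:\R^d\to\C^{n+1}$, $f\not\equiv0$, such that
\begin{equation}\label{eq:unstable}
\nu f+\Delta^2f-\tfrac14y\cdot\nabla f=D\cN(U)f,\qquad
|y\cdot\nabla f|+\sum_{i\le4}|\nabla^if|\le C\jy^{-4}.
\end{equation}
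The equation says that $t^\nu f(x/t^{1/4})$ solves the linearisation of $\cF=0$ at $U(x/t^{1/4})$.
We first consider the steady state.

\begin{lemma}\label{lem:Qunstable}
There are $\nu_0>0$ and a non-zero $f_0\in\bigcap_mH^m(\R^d)$ with $\nu_0f_0+\Delta^2f_0=D\cN(Q)f_0$.
\end{lemma}

\begin{proof}
We have $\Delta^2Q=VQ$, where $V$ is bounded and $|y|^4V\to\Lambda$ at infinity.
If $f\cdot Q=0$, then linearising~\eqref{eq:ext} gives $\Delta^2f-D\cN(Q)f=(\Delta^2f)^\top-Vf$.
Consider the quadratic form $\int|\Delta f|^2-V|f|^2$ on $\{f\in H^2:f\cdot Q=0\}$.

By~\eqref{eq:Rellich} and the sharpness of Rellich's inequality, there is a $\varphi\in C_c^\infty(\R^d\setminus\{0\})$ with $\int|\Delta\varphi|^2<\Lambda\int\varphi^2|y|^{-4}$.
The unit tangent field $\mathbf e$ along $Q$ satisfies $|y||\nabla\mathbf e|+|y|^2|\nabla^2\mathbf e|\to0$ at infinity.
Hence the form is negative at $\varphi(\cdot/r)\,\mathbf e$ for large $r$.

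Let $-\nu_0<0$ be its infimum over $\|f\|_{L^2}=1$.
Since $V\to0$ at infinity, $\int V|f|^2$ is weakly continuous on $H^2$, and so the infimum is attained.
A minimiser solves the stated equation.
It lies in every $H^m$ by elliptic regularity.
\end{proof}

\begin{lemma}\label{lem:unstable}
For large $j$, all the expanders in Theorem~\ref{thm:match} are unstable.
\end{lemma}

\begin{proof}
It suffices to consider a sequence of these expanders with $j\to\infty$.
Set $\eps:=r_U^4/4\to0$, $\cA_\eps:=D\cN(\tilde U)$ and $\cA_0:=D\cN(Q)$.
These are operators of order three.
Their coefficients are $O(\jy^{-1})$ uniformly, and those of $\cA_\eps$ converge locally uniformly to those of $\cA_0$.
We will solve
\begin{equation}\label{eq:eigen}
\nu f+\Delta^2f-\eps\,y\cdot\nabla f=\cA_\eps f\quad\text{with }\Re\nu\ge\nu_0/2.
\end{equation}
After rescaling, this is the equation in~\eqref{eq:unstable} with eigenvalue $\nu/r_U^4$.

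{\bf Step 1.}
The evolution operator of $-\Delta^2+\eps\,y\cdot\nabla$ is
\begin{equation*}
S_\eps(\tau)g(y)=\int K\big(e^{\eps\tau}y-y',t_\eps(\tau)\big)g(y')\,dy',\qquad t_\eps(\tau):=\frac{e^{4\eps\tau}-1}{4\eps},\quad t_0(\tau):=\tau.
\end{equation*}
For $0\le\eps\le1$ and $i\le4$ we have $\|\nabla^iS_\eps(\tau)g\|_\infty\le C(1+1/\tau)^{i/4}\|g\|_\infty$.
Hence, for $\Re\nu>0$, the operator $R_\eps(\nu):=\int_0^\infty e^{-\nu\tau}S_\eps(\tau)\,d\tau$ is bounded from $C_b(\R^d)$ to $C_b^{3,1/2}(\R^d)$.
It is a right inverse of $\nu+\Delta^2-\eps\,y\cdot\nabla$.
Because the coefficients of $\cA_\eps$ decay, $T_\eps(\nu):=\cA_\eps R_\eps(\nu)$ is a holomorphic family of compact operators on $C_b$.

For fixed $\tau$, the kernel of $\nabla^iS_\eps(\tau)$ converges in $L^1(dy')$ to that of $\nabla^iS_0(\tau)$, locally uniformly in $y$.
By dominated convergence and the decay of the coefficients, $T_\eps(\nu)\to T_0(\nu)$ in norm, locally uniformly in $\nu$.

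{\bf Step 2.}
We have $\|T_0(\nu)\|\to0$ as $\nu\to+\infty$, while $(\nu_0+\Delta^2)f_0$ is in the kernel of $1-T_0(\nu_0)$.
By the analytic Fredholm theorem, $1-T_0$ is invertible on some circle about $\nu_0$ of radius less than $\nu_0/2$.
So is $1-T_\eps$ for small $\eps$, with uniformly bounded inverse.
Suppose that $1-T_\eps$ were invertible throughout the enclosed disc for arbitrarily small $\eps$.
The maximum principle would then bound $(1-T_\eps(\nu_0))^{-1}$ uniformly, and $1-T_0(\nu_0)$ would be invertible, which is false.
Thus for small $\eps$ there are $\nu$ in the disc and $g\ne0$ with $g=T_\eps(\nu)g$.
Then $f:=R_\eps(\nu)g$ is a non-zero solution of~\eqref{eq:eigen}.

{\bf Step 3.}
If $|g|\le\jy^{-m}$ with $0\le m\le5$, then for $i\le3$
\begin{equation*}
|\nabla^iS_\eps(\tau)g|\le C(1+\tau^{-3/4})\big(1+t_\eps(\tau)\big)^{m/4}\jy^{-m}.
\end{equation*}
Since $t_\eps(\tau)\le\tau e^{4\eps\tau}$, this is integrable against $e^{-\tau\Re\nu}$ once $10\eps<\nu_0$.
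So $\nabla^if=O(\jy^{-m})$ for $i\le3$, and $g=\cA_\eps f=O(\jy^{-m-1})$.
Starting from $m=0$, we reach $\nabla^if=O(\jy^{-5})$ for $i\le3$.
Interior $L^q$ and Schauder estimates for $\Delta^2$ on unit balls now give $\nabla^4f=O(\jy^{-4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profiles}]
For the profiles of Theorem~\ref{thm:match}, $\sup|\nabla U|$ is comparable to $e^{\pi j/\omega}$, because $Q$ is not constant.
Hence profiles whose indices differ by more than a fixed constant are distinct.
This gives (i).
For a given small $\ell$, all large $j$ with $c\,\ell_j^*\ge|\ell|$ are admissible.
Together with Lemma~\ref{lem:unstable}, this gives (ii).
\end{proof}

\section{Profiles yield solutions on closed manifolds}\label{sect:glue}
In this section $U$ is any shrinker or expander whose cone $\cC$ is smooth away from the origin; equivariance plays no role.
We treat both cases at once.
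The sign $\pm$ is $-$ for a shrinker and $+$ for an expander.
We use normal coordinates at $x_0$, and we write $|x|:=\dist(x,x_0)$.
We set
\begin{equation*}
\rho:=(|x|^4+|t|)^{1/4},\qquad H:=\R^d\times\{\pm t>0\},\qquad M_\delta:=M\times\{0<\pm t<\delta\}.
\end{equation*}
The map $W_0:=U(x/|t|^{1/4})$ solves~\eqref{eq:flow} on $H$, and equals $\cC$ at $t=0$.
It satisfies $|\nabla^iW_0|\le C\rho^{-i}$ for $i\le4$, and $|\p_tW_0|\le C\rho^{-4}$.

Let $u_*:M\setminus\{x_0\}\to S^n$ be smooth, and suppose that for some $\beta\in(0,1]$
\begin{equation}\label{eq:data}
|\nabla^i(u_*-\cC)|\le C_i|x|^{\beta-i}\quad\text{near }x_0,\text{ for all }i.
\end{equation}
Let $\chi$ be a radial cut-off function, supported in the chart and equal to one near $x_0$.
Let $\chi_0$ be a smooth function which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$.
Our approximate solution is
\begin{equation*}
W:=\chi W_0+\chi_0\big(|x|^4/|t|\big)\,(u_*-\chi\cC).
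\end{equation*}
It equals $u_*$ at $t=0$, and $|W|\to1$ uniformly as $t\to0$.
Near $x_0$ we have $|\nabla^i(W-W_0)|\le C\rho^{\beta-i}$ for $i\le4$, and $|\p_t(W-W_0)|\le C\rho^{\beta-4}$.

Let $\cL$ be the linearisation of $\cF$ at $W$ on $M$, and let $\cL_0=\p_t+\Delta^2-\cA$ be the Euclidean linearisation at $W_0$.
The metric is Euclidean up to $O(|x|^2)$.
Hence~\eqref{eq:structure} gives, for small $|t|$,
\begin{equation}\label{eq:errors}
|\cF(W)|\le C\rho^{\beta-4}\text{ on }M,\qquad
|(\cL-\cL_0)v|\le C\sum_{i\le4}\rho^{\beta+i-4}|\nabla^iv|\text{ near }x_0.
\end{equation}

Fix $q:=2(d+4)$.
For $0<\alpha<1$ we define spaces $Y_\alpha$ and $X_\alpha$, over $H$ or over $M_\delta$, by the norms
\begin{align*}
\|f\|_{Y_\alpha}&:=\sup_{r>0}r^{4-\alpha-(d+4)/q}\|f\|_{L^q(\{r\le\rho<2r\})},\\
\|v\|_{X_\alpha}&:=\|\p_tv\|_{Y_\alpha}+\|\nabla^4v\|_{Y_\alpha}+\sum_{i\le3}\sup\rho^{i-\alpha}|\nabla^iv|.
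\end{align*}
For an expander we also require that elements of $X_\alpha$ vanish at $t=0$.

We use the standard linear theory of $\p_t+\Delta^2$~\cite{Solonnikov}: the local $L^q$ and Schauder estimates, in the interior and up to an initial time, and solvability in $L^q$ on closed manifolds.
We also use the parabolic Sobolev embedding.
For our $q$, it says that $L^q$ bounds on $v$, $\p_tv$ and $\nabla^4v$ control the H\"older norms of $\nabla^iv$, $i\le3$, with exponent $1/2$ in $x$ and $1/8$ in $t$.

We have two preparatory lemmas.
The first shows that no information on the spectrum of $U$ is needed.

\begin{lemma}\label{lem:model}
For all $\alpha$ outside a discrete subset of $(0,1)$, the operator $\cL_0:X_\alpha(H)\to Y_\alpha(H)$ has a bounded right inverse.
\end{lemma}

\begin{proof}
{\bf Step 1.}
Writing $z=(x,t)$, we set
\begin{equation*}
\cK f(z):=\int_H\big(K(z-z')-K(-z')\big)f(z')\,dz'.
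\end{equation*}
Then $(\p_t+\Delta^2)\cK f=f$, with $f$ extended by zero.
In the expander case $\cK f=0$ for $t\le0$.
By homogeneity $|K|\le C\rho^{-d}$, and the kernel of $\cK$ is $O(\rho(z)\rho(z')^{-d-1})$ when $\rho(z')\ge4\rho(z)$.

Let $D_rf:=r^4f(rx,r^4t)$, $\mathbb A:=H\cap\{1\le\rho<2\}$ and $E:=L^q(\mathbb A;\C^{n+1})$.
Suppose that $f$ is supported in $\{r\le\rho<2r\}$ and that $\|D_rf\|_E\le1$.
The kernel bounds and H\"older's inequality give
\begin{equation}\label{eq:offdiag}
|\cK f|\le C\min\{1,1/r\}\quad\text{on }\{1/2\le\rho\le4\}.
\end{equation}
By the local estimates, the same bound holds for $\p_t\cK f$ and $\nabla^4\cK f$ in $E$, and for the H\"older norms of $\nabla^i\cK f$, $i\le3$, on $\mathbb A$.
Summing over dyadic $r$ and rescaling, we see that $\cK:Y_\alpha\to X_\alpha$ is bounded for $0<\alpha<1$.
It remains to invert $1-\cT$ on $Y_\alpha$, where $\cT:=\cA\cK$.
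The coefficient of $\nabla^i$ in $\cA$ is $O(\rho^{i-4})$ and homogeneous, so $\cT$ commutes with every $D_r$.

{\bf Step 2.}
We first consider homogeneous functions.
Let $E^\circ$ be the space of dilation-invariant functions on $H$, with the norm of $E$.
For $0<\Re\zeta<1$, the operators $\cT_\zeta:=\rho^{4-\zeta}\cT\rho^{\zeta-4}$ form a holomorphic family on $E^\circ$, and they are compact by Step~1.

Let $f$ be a unit vector in $E^\circ$, and set $v:=\cK(\rho^{\zeta-4}f)$.
Then $v$ is homogeneous of degree $\zeta$.
For $\Re\zeta$ in a compact subset of $(0,1)$, the H\"older norms of $\nabla^iv$, $i\le3$, on $\mathbb A$ are uniformly bounded.
Dilation by $r=e^{\pi/|\Im\zeta|}$ multiplies $\nabla^iv$ by $-r^{\Re\zeta-i}$, and $r\to1$ as $|\Im\zeta|\to\infty$.
Hence $\nabla^iv\to0$ uniformly on $\mathbb A$, and $\|\cT_\zeta\|\to0$.
By the analytic Fredholm theorem, each closed substrip contains only finitely many $\zeta$ for which $1-\cT_\zeta$ has a kernel.
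Let $\alpha$ be different from the real parts of all such $\zeta$.

{\bf Step 3.}
We identify $f$ with the sequence $f_m:=(D_{2^m}f)|_{\mathbb A}\in E$, $m\in\Z$.
The norm of $Y_\alpha$ is equivalent to $\sup_m2^{-\alpha m}\|f_m\|_E$.
By Step~1, $(\cT f)_m=\sum_lT_lf_{m-l}$, where the $T_l$ are compact and $\|T_l\|\le C\min\{1,2^l\}$.
Thus $\hat T(\zeta):=\sum_l2^{-\zeta l}T_l$ is compact and holomorphic for $0<\Re\zeta<1$.

The kernel of $1-\hat T(\zeta)$ is finite-dimensional.
It corresponds to the solutions of $f=\cT f$ with $D_2f=2^\zeta f$, and the group $(D_r)_{r>0}$ acts continuously on this space.
If it is non-trivial, then it contains a common eigenvector, that is, a homogeneous solution of degree $\zeta'-4$ with $\Re\zeta'=\Re\zeta$.
By Step~2, $1-\hat T(\zeta)$ is therefore injective, and so invertible, whenever $\Re\zeta=\alpha$.

As a function of $2^{-\zeta}$, the inverse is holomorphic near the circle of radius $2^{-\alpha}$.
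Its Laurent coefficients $S_l$ thus satisfy $\sum_l2^{-\alpha l}\|S_l\|<\infty$.
Convolution with $(S_l)$ is a bounded inverse of $1-\cT$ on $Y_\alpha$.
\end{proof}

We fix such an $\alpha$ in $(0,\beta)$, and drop it from the notation.

\begin{lemma}\label{lem:inverse}
For small $\delta$, the operator $\cL:X(M_\delta)\to Y(M_\delta)$ has a right inverse $\cG$ whose norm is bounded independently of $\delta$.
If $U$ is an unstable expander, then $\cL$ also has a non-trivial kernel.
\end{lemma}

\begin{proof}
Let $\cL'$ be the operator on $H$ which equals $\cL$ on $\{|x|<4r,\ |t|<r^4\}$ and $\cL_0$ elsewhere.
By~\eqref{eq:errors}, $\|\cL'-\cL_0\|_{X\to Y}\le Cr^\beta$.
We fix $r$ so small that $\cL'$ has a bounded right inverse $\cG'$, and we take $\delta<r^4$.

Let $f\in Y(M_\delta)$.
Let $f_1$ be its restriction to $\{|x|<2r\}$, extended by zero to $H$.
Set $v_1:=\chi_1\cG'f_1$, where $\chi_1\in C_c^\infty(B_{4r})$ equals one on $B_{3r}$.
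Then $f_2:=f-\cL v_1$ vanishes for $|x|<2r$, and $\|f_2\|_{L^q(M_\delta)}\le C\|f\|_Y$.

Let $v_2$ solve $(\p_t+\Delta^2)v_2=f_2$ on $M_\delta$, with zero data at the earlier end of the time interval.
Extending it by zero to earlier times, we obtain
\begin{equation*}
\|\p_tv_2\|_{L^q}+\|\nabla^4v_2\|_{L^q}+\delta^{-1/8}\sum_{i\le3}\sup|\nabla^iv_2|\le C\|f\|_Y,
\end{equation*}
with $C$ independent of $\delta$.
Let $\chi_2$ vanish on $B_r$ and equal one outside $B_{2r}$.
Then $\cL(v_1+\chi_2v_2)-f$ is supported outside $B_r$, and involves at most three derivatives of $v_2$, with bounded coefficients.
Its $Y$-norm is at most $C\delta^{1/8}\|f\|_Y$, and a Neumann series yields $\cG$.

Now let $\nu$ and $f$ be as in~\eqref{eq:unstable}.
We may assume that $\Re f(y_0)\ne0$ for some $y_0$.
Set
\begin{equation*}
h:=\delta^{\alpha/4}\Re\big((t/\delta)^\nu f(x/t^{1/4})\big).
\end{equation*}
Then $\cL_0h=0$.
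For $0<t<\delta$ we have $|\nabla^ih|\le Ct^{\alpha/4}\rho^{-i}$ for $i\le4$, and $|\p_th|\le Ct^{\alpha/4}\rho^{-4}$.
Hence $\chi h\in X(M_\delta)$, and~\eqref{eq:errors} gives $\|\cL(\chi h)\|_Y\le C\delta^{\alpha/4}$.
Evaluating at $(\delta^{1/4}y_0,\delta)$, we see that $\|\chi h\|_X\ge c$.
So for small $\delta$, $\chi h-\cG\cL(\chi h)$ is a non-zero element of the kernel of $\cL$.
\end{proof}

\begin{theorem}\label{thm:glue}
For all small $\delta$ there is a $v\in X(M_\delta)$, with $\|v\|_X\to0$ as $\delta\to0$, such that $u:=(W+v)/|W+v|$ has the following properties.
It is a smooth solution of~\eqref{eq:flow} away from $(x_0,0)$, on $M\times[-\delta/2,0]$ for a shrinker and on $M\times[0,\delta]$ for an expander.
Near $(x_0,0)$ it satisfies
\begin{equation}\label{eq:close}
|\nabla^iu|\le C_i\rho^{-i}\quad\text{and}\quad|\nabla^i(u-W_0)|\le C_i\rho^{\alpha-i}\quad\text{for all }i.
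\end{equation}
For an expander, $u(\cdot,0)=u_*$.
For an unstable expander, there are uncountably many distinct such maps $u$.
\end{theorem}

\begin{proof}
Write $\cF(W+v)=\cF(W)+\cL v+\cQ(v)$.
By~\eqref{eq:structure}, for small $v,\tilde v\in X$ we have
\begin{equation*}
|\cQ(v)-\cQ(\tilde v)|\le C\rho^{2\alpha-4}\big(\|v\|_X+\|\tilde v\|_X\big)\|v-\tilde v\|_X,
\end{equation*}
with $C$ independent of $\delta$.
Next, $\|\cF(W)\|_{Y(M_\delta)}\to0$ as $\delta\to0$.
Indeed, by~\eqref{eq:errors} the scales $r\le r_1$ contribute at most $Cr_1^{\beta-\alpha}$, and the others at most $C(r_1)\delta^{1/q}$.
Hence, for every $v_0\in\ker\cL$ with $\|v_0\|_X\le\delta$, the contraction principle gives a small solution of
\begin{equation*}
v=v_0-\cG\big(\cF(W)+\cQ(v)\big).
\end{equation*}
Then $w:=W+v$ solves $\cF(w)=0$, and different choices of $v_0$ give different maps $w$.

Since $\cN$ has order three, $\cN(w)$ is locally H\"older continuous.
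By the Schauder estimates, $w$ is smooth on the stated set.
To obtain~\eqref{eq:close}, we rescale a region $\{\rho\sim r\}$ to unit size.
The Schauder estimates bound all derivatives of $w$ and $W_0$ there, uniformly in $r$.
For a shrinker these are interior estimates on backward cylinders; for an expander we also use the initial values $u_*$ and $\cC$.
The difference $w-W_0$ is $O(r^\alpha)$.
It solves a linear parabolic system with uniformly smooth coefficients, whose right-hand side is $O(r)$ in every $C^m$.
For an expander, its initial value is $O(r^\beta)$ in every $C^m$, by~\eqref{eq:data}.
Therefore all of its derivatives are $O(r^\alpha)$, and~\eqref{eq:close} follows.

Finally, suppose that $U$ is an expander.
Then $w(\cdot,0)=u_*$.
By~\eqref{eq:ext}, $|w|-1$ is a smooth solution of the linear biharmonic heat equation for $t>0$.
Its $L^2$ norm is non-increasing and tends to zero as $t\searrow0$, so $|w|\equiv1$.
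Thus $u=w$, and the last claim follows from Lemma~\ref{lem:inverse}.
\end{proof}

\section{Non-uniqueness from smooth initial data}\label{sect:final}
We now join a shrinker to several expanders.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\Omega$ satisfying~\eqref{eq:Rellich}, with $\Omega=\mathrm{id}$ if $n=d\le9$.
Let $m$ be a positive integer.
By Theorem~\ref{thm:profiles} there is a shrinker $U^-$, with cone $\cC_\ell$, such that each of $\cC_\ell$ and $\cC_{-\ell}$ is the cone of at least $m$ unstable expanders.

{\bf Step 1.}
After rotating the target we may assume that $f(x_0)=\Upsilon(0)$.
A modification which is small both in $H^2$ and uniformly makes $f$ constant near $x_0$.
Let $\vartheta:\R\to\R$ be smooth, with $\vartheta=\phi_\infty+\ell$ on $(-\infty,-2]$ and $\vartheta=0$ on $[-1,\infty)$.
For small $r$, we define
\begin{equation*}
u_*(x):=\Upsilon(\vartheta)(x/r)\ \text{ for }|x|<r,\qquad u_*:=f\ \text{ elsewhere}.
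\end{equation*}
Then $u_*=\cC_\ell$ near $x_0$, and $\|u_*-f\|_{H^2}\le Cr^{(d-4)/2}$.
We fix $r$ small, and take $\chi$ supported where $u_*=\cC_\ell$.

Theorem~\ref{thm:glue}, applied to $U^-$ and $u_*$, gives a solution $u^-$ on $M\times[-\delta/2,0]$.
Set $u_0:=u^-(\cdot,-\delta/2)$.
Since $|x|^{-2}\in L^2(M)$ and $\|v\|_X\to0$, dominated convergence shows that $u_0\to u_*$ in $H^2$ as $\delta\to0$.

For small $\delta$, $u_0$ is uniformly close to a map which equals $f$ outside $B_r$ and has the form $\Upsilon(\tilde\vartheta)$ in $B_r$.
Here $\tilde\vartheta$ is zero at the centre and near the boundary.
The maps $\Upsilon(\tau\tilde\vartheta)$, $0\le\tau\le1$, show that $u_0$ is homotopic to $f$.
We fix a small $\delta$.

{\bf Step 2.}
By~\eqref{eq:close}, the map $u^-(\cdot,0)$ satisfies~\eqref{eq:data}, with cone $\cC_\ell$ and with $\beta$ equal to the exponent $\alpha$ of Step~1.
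We apply Theorem~\ref{thm:glue} to this map and to each of $m$ unstable expanders with cone $\cC_\ell$, using a common small $\delta'$.
For each expander we obtain uncountably many solutions on $M\times[0,\delta']$ with initial value $u^-(\cdot,0)$.
We attach each of them to $u^-$ and shift time, so that $T=\delta/2$ and $T'=T+\delta'$.

Away from $x_0$ the two pieces are smooth up to $t=T$, and their time derivatives agree there by~\eqref{eq:flow}.
Properties (i) and (iii) now follow from~\eqref{eq:close}.

{\bf Step 3.}
Let $\rho$ now denote the parabolic distance to $(x_0,T)$.
We have $|\nabla^2u|\le C|x|^{-2}$, so $u\in C([0,T'];H^2)$ by dominated convergence.
We also have $|\p_tu|+|\nabla^4u|\le C\rho^{-4}$, which is square integrable in space-time because $d+4>8$.
Cutting off near $(x_0,T)$ shows that these are the weak derivatives of $u$, so $u$ is a weak solution.
The identity~\eqref{eq:energy} holds on time intervals which do not contain $T$.
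By continuity it holds on all intervals.
This proves (ii).

{\bf Step 4.}
Suppose that $n=d\le9$, and that $M$ is connected and oriented.
Let $\Upsilon(\phi)$ be one of our expanders with cone $\cC_{-\ell}$.
Its reflection in the equator is $\Upsilon(2\phi_\infty-\phi)$.
This is an unstable expander with cone $\cC_\ell$, and we include it in Step~2.

The map $u^-(\cdot,0)$ is uniformly close to $u_*$.
So, just after time $T$, each solution is again uniformly close to a map which equals $f$ outside $B_r$ and $\Upsilon(\tilde\vartheta)$ in $B_r$, with $\tilde\vartheta=0$ near the boundary.
For the original expanders, $\tilde\vartheta=0$ at the centre, and the degree is that of $f$.
For the reflected one, $\tilde\vartheta=2\phi_\infty$ at the centre.
The degree then differs from that of $f$ by
\begin{equation*}
\pm\int_0^{2\phi_\infty}\sin^{d-1}\tau\,d\tau\Big/\int_0^\pi\sin^{d-1}\tau\,d\tau,
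\end{equation*}
which is non-zero because $2\phi_\infty$ is an odd multiple of $\pi$.
\end{proof}

\begin{remark}
Localising the energy identity does not single out one of these solutions.
By (i), a cut-off at parabolic distance $r$ from $(x_0,T)$ produces errors of size $O(r^{d-4})$ in the local form of~\eqref{eq:energy}.
Hence all of the solutions satisfy that form as well.
\hfill$\blacklozenge$
\end{remark}

\end{document}
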